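# An existence h-principle for closed exact Lagrangians in Weinstein domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eliashberg, Ganatra and Lazarev asked whether every exact Lagrangian in a Weinstein domain is regular, and whether a closed one must have nonzero homology class. We answer both questions negatively in every dimension $2n\ge4$. For $n\ge3$ we show that every almost symplectic embedding of a Weinstein domain into a simply connected Weinstein domain is homotopic to an exact symplectic embedding, once a smoothly trivial Weinstein cobordism is attached to the target. Hence a closed $n$-manifold is an exact Lagrangian in some Weinstein structure on $\mathbb R^{2n}$ if and only if it has a totally real embedding in $\mathbb C^n$.

## 1. Introduction

An exact Lagrangian $L$ in a Weinstein domain is *regular* if the Weinstein structure can be deformed, keeping $L$ Lagrangian, until the Liouville field is tangent to $L$. A closed oriented regular Lagrangian has primitive homology class [EGL, Lemma 2.4]. The following is [EGL, Problem 2.5] for domains; see also [E, Problem 5.1].

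> Is every exact Lagrangian in a Weinstein domain regular? Is the homology class of a closed exact Lagrangian always primitive, or at least nonzero?

### Previous results

- The homological question has a positive answer in cotangent bundles (Abouzaid and Kragh [K]). Seidel [Se] proved nonvanishing for Lagrangian spheres in sufficiently stabilized Milnor fibres.
- Breen, Roy and Wang [BRW] recently proved that Lagrangian discs in Weinstein 4-manifolds are regular up to deformation equivalence.
- Non-regular Lagrangians are known in cobordisms with a *nonempty negative end* (Eliashberg–Murphy [EM], Murphy [Mu], Dimitroglou Rizell–Golovko [DG]).
- Gromov [G1] and Muller [Ml] found exotic symplectic Euclidean spaces containing closed exact Lagrangians, but without convexity at infinity. Convex exotic structures were first found by Seidel and Smith [SS].
- Existence h-principles are known for embeddings of *flexible* domains [EM, L1] and for Lagrangians with *nonempty boundary* [L1]. Closed Lagrangians with prescribed topology were constructed in [EGL, L3], and these are all regular.

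To my knowledge, no non-regular Lagrangian in a Weinstein domain was known.

### New results

**Theorem A.** *Let $n\ge2$, and let $\Sigma$ be a surface of genus two with one boundary component. The Weinstein domain $D^*T^{n-1}\times\Sigma$ contains a null-homologous, hence non-regular, exact Lagrangian torus. There is also a contractible 4-dimensional Weinstein domain containing an exact Lagrangian torus.*

A codimension-zero embedding is *almost symplectic* if it preserves the homotopy class of almost complex structures. An embedding $\varphi$ of Liouville domains is *exact* if $\varphi^*\lambda'=c\lambda+dh$ for some constant $c>0$.

**Theorem B.** *Let $V$ and $W$ be Weinstein domains of dimension $2n\ge6$, with $W$ simply connected and $V$ possibly disconnected. Let $f\colon V\to W$ be an almost symplectic embedding. Then there is a smoothly trivial Weinstein cobordism $C$ such that $f$ is homotopic to an exact embedding $V\to W\cup C$.*

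Taking $V=D^*L$ shows that every closed totally real submanifold $L^n\subset W$ is homotopic to an exact Lagrangian in $W\cup C$. The cobordism cannot be omitted, since the standard ball contains no closed exact Lagrangian [G1].

**Corollary C.** *For $n\ge3$, a closed $n$-manifold has an exact Lagrangian embedding into some finite type Weinstein (equivalently, Stein) structure on $\mathbb R^{2n}$ if and only if it has a totally real embedding into $\mathbb C^n$. This includes all tori and all closed orientable 3-manifolds.*

**Corollary D.** *Let $W^6$ be a simply connected Weinstein domain. Any class in $H_3(W;\mathbb Z)$, including zero and divisible classes, is represented by a Lagrangian sphere after attaching a smoothly trivial Weinstein cobordism. For every $k$, some finite type Stein structure on $\mathbb R^6$ contains $k$ pairwise disjoint Lagrangian spheres.*

We do not decide whether connected Lagrangians with nonempty boundary in Weinstein domains are always regular.

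### Method

The key idea of Lazarev [L1] is that a Weinstein cobordism changes its negative boundary only along a set of dimension less than $n$, so anything in general position passes through it. He combines this with the decomposition of a Weinstein domain into a flexible domain and two handles.

We use both facts to embed $V$ in a domain whose excess top homology is carried by Lagrangian tori. We kill these classes with a Liouville cobordism, constructed in §3, that changes the cosphere bundle of a torus only near one section. That section has dimension $n$, one too many for general position. In §4 we remove the resulting intersection points in pairs.

## 2. Extensions and amalgams

We write $\widehat A$ for the completion of a Liouville domain $A$, and round corners without comment. Weinstein structures may be Morse–Bott, since a small perturbation makes them Morse. Homology has integer coefficients.

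Let $U\subset A$ be a Liouville subdomain, with the restricted Liouville form. The Liouville flow embeds $\widehat U$ in $\widehat A$ as an open set. The *trapped set* $\operatorname{Tr}(U,A)\subset\partial U$ is the compact set of points whose forward trajectory never reaches $\partial A$. We identify the other points of $\partial U$ with their images in $\partial A$. We call $A$ a *Weinstein extension* of $U$ if it is obtained from $U$ by attaching a Weinstein cobordism.

We use the following known results.

**(F1)** Liouville homotopic domains embed exactly in each other, by embeddings homotopic to the identity [CE, Proposition 11.8].

**(F2)** The cobordism in a Weinstein extension of $U$ can be reattached along any contact isotopy of $\partial U$. By Gray stability it can also be carried along any Liouville homotopy of $U$. Both operations change the extension by a Liouville homotopy [CE, Chapters 11–12]. The Gray isotopy is stationary wherever the homotopy is constant.

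**(F3)** Suppose an almost complex manifold of dimension $2n\ge6$ is obtained from a Weinstein domain $U$ by attaching handles of index at most $n$. Then it has the structure of a Weinstein extension of $U$ with these handles, in the given almost complex class rel $U$ [CE, Theorem 13.1].

**(F4)** Every Weinstein domain of dimension $2n\ge6$ is Weinstein homotopic to a flexible domain followed by a smoothly trivial cobordism with two handles $H^{n-1},H^n$ ([L2]; [L1, Theorem 2.1]). Flexible structures in the same almost complex class are Weinstein homotopic [CE, Chapter 14].

**(F5)** Suppose a closed Legendrian $\Lambda\subset\partial U$ is identified with the boundary of a compact manifold $D$. Attaching $T^*D$ along $\Lambda$ gives a Weinstein extension of $U$ with trapped set $\Lambda$, in which $D$ is a Lagrangian tangent to the Liouville field [EGL, §2].

The next lemma is the general position idea of [L1], stated so that it also applies to Liouville cobordisms.

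**Lemma 1.** *Let $U$ be a Liouville subdomain of both $A$ and $B$, with disjoint trapped sets. Then there is a Liouville domain $Y$, their* amalgam*, with*
$$\widehat Y=\widehat A\cup\widehat B,\qquad \widehat A\cap\widehat B=\widehat U .$$
*It satisfies $\operatorname{Tr}(A,Y)=\operatorname{Tr}(U,B)$ and $\operatorname{Tr}(B,Y)=\operatorname{Tr}(U,A)$. If $B$ is a Weinstein extension of $U$, then $Y$ is a Weinstein extension of $A$ with the same handles.*

*Proof.* Moving a boundary along Liouville trajectories changes neither completions nor trapped sets. Choose a compact neighbourhood $O\subset\partial U$ of $\operatorname{Tr}(U,B)$ that misses $\operatorname{Tr}(U,A)$.

Trajectories starting near $O$ reach $\partial A$, so we can enlarge $U$ inside $A$ until $\partial U=\partial A$ near $O$. Enlarge $B$ to contain the new $U$. Trajectories starting near $\partial U\setminus\operatorname{int}O$ reach $\partial B$, so we can shrink $B$ until $\partial B=\partial U$ near that set.

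Now $A\setminus U$ and $B\setminus U$ are attached to disjoint parts of $\partial U$. The union $Y=A\cup_UB$ has all the stated properties. ∎

**Lemma 2** (Lazarev; compare [L3, Theorem 1.2]). *Let $V',V''$ be Weinstein structures on one compact manifold of dimension $2n\ge6$, in the same almost complex class. Then there is a Weinstein extension $Z=V''\cup H^{n-1}\cup H^n$ such that the inclusion $V''\to Z$ is a homotopy equivalence and is homotopic to an exact embedding $V'\to Z$.*

*Proof.* By (F4) and (F2), after homotopy both structures are smoothly trivial two-handle extensions of one flexible domain. Their trapped sets are compact unions of submanifolds of dimension at most $n-1$ in a $(2n-1)$-manifold. A generic contact isotopy makes them disjoint. Take the amalgam, and undo the homotopy of $V''$ by (F2). ∎

## 3. A null-homologous exact torus

Let $K=\mathbb R^{n-1}/\mathbb Z^{n-1}$ and $T=K\times\mathbb R/\mathbb Z$, with coordinates $(\theta,t)$ and dual coordinates $(p,q)$. In the cosphere bundle of $T$ consider the section
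$$P=\{p=0,\ q<0\}.$$
For $w\in H^1(T)=[T,U(1)]$, let $\tau_w$ be the complex trivialization of the tangent bundle of $T^*T$ given by the frame $(\partial_\theta,\partial_t)$ with one vector multiplied by $w$. Its homotopy class does not depend on the linear coordinates used on $T$.

**Proposition 3.** *For $n\ge2$ there is a Liouville domain $X^{2n}$, Liouville homotopic to a Weinstein domain, with the following property. For every neighbourhood $O$ of $P$, some Liouville subdomain of $X$ can be identified with a disc bundle $D^*T$ so that:*

1. *$\operatorname{Tr}(D^*T,X)\subset O$;*
2. *$K\times\{0\}\to X$ is an isomorphism on homology.*

*If $n\ge3$, and a class $w\in H^1(T)$ with $w|_K=[d\theta_2]$ is given, we can also arrange that:*

3. *$\tau_w$ extends to a trivialization of $TX$.*

We use Hamiltonian connections with nowhere vanishing curvature, as in Weinstein's fat bundles [We]. The torus is a relative of those found in McDuff's non-Weinstein domains in [CLMM].

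*Proof.* **The surface.** Let $\Sigma$ be the intersection of the curve $y^2=x^5+1$ with a large ball. It has genus two and one boundary component. The automorphism
$$g(x,y)=(\zeta x,-y),\qquad \zeta=e^{2\pi i/5},$$
has order ten. The holomorphic forms $dx/y$ and $x\,dx/y$ on the compactified curve have eigenvalues $\mu_1=-\zeta$ and $\mu_2=-\zeta^2$. Together with their conjugates, these are the four primitive tenth roots of unity.

Represent the classes of these two forms by closed forms $\eta_1,\eta_2$ supported in $\operatorname{int}\Sigma$, with $g^*\eta_j=\mu_j\eta_j$. Then
$$i\int\eta_j\wedge\bar\eta_j>0,\qquad \int\eta_1\wedge\eta_2=\int\eta_1\wedge\bar\eta_2=0,$$
where the vanishing follows from invariance of the integral under $g$. Choose integers $k_1>0>k_2$ with $e^{2\pi ik_j/10}\mu_j=1$. Rescale the forms so that $2\pi k_j\, i\int\eta_j\wedge\bar\eta_j$ equals $1$ for $j=1$ and $-1$ for $j=2$.

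Choose a $g$-invariant Weinstein structure on $\Sigma$, with Liouville form $\beta$ and $\int d\beta=1$. On the end $[1,\infty)\times\mathbb R/\mathbb Z$ of $\widehat\Sigma$ we have $\beta=s\,dt$, and $g$ translates $t$. Let $\beta_0$ be an invariant 1-form on $\widehat\Sigma$ equal to $dt$ on the end. The group $\mathbb Z/10$ acts freely on $T^*K\times\widehat\Sigma$, by $\theta_1\mapsto\theta_1+\frac1{10}$ together with $g$.

**Curvature.** Consider a finite sum $\alpha=\sum A_a\sigma_a$, where the $A_a$ are functions on $T^*K$ and the $\sigma_a$ are 1-forms on $\widehat\Sigma$. Put
$$[\alpha]=\sum_{a<b}\{A_a,A_b\}\,\sigma_a\wedge\sigma_b,\qquad \{A,B\}=A_p\cdot B_\theta-A_\theta\cdot B_p .$$
For $\lambda=p\,d\theta+\alpha$, expanding the $n$-th power gives
$$(d\lambda)^n=n\,(dp\wedge d\theta)^{n-1}\wedge R(\alpha),\qquad R(\alpha)=d_\Sigma\alpha-[\alpha].$$
So $d\lambda$ is symplectic wherever $R(\alpha)>0$.

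Let $\rho(p)\ge|p|$ be smooth, positive, a nondecreasing function of $|p|$, and equal to $|p|$ for $|p|\ge1$. Call a function on $T^*K$ *homogeneous* if it is positively homogeneous of degree one in $p$ on $\{|p|\ge1\}$. Homogeneous functions are $O(\rho)$ and are closed under Poisson brackets.

Set $h_1=(\rho+p_1)/2$, $h_2=(\rho-p_1)/2$ and $A_j=h_je^{2\pi ik_j\theta_1}$. The real form
$$\alpha_1=\sum_{j=1,2}\bigl(A_j\eta_j+\bar A_j\bar\eta_j\bigr)$$
is invariant, and $d_\Sigma\alpha_1=0$. Since $\{A_j,\bar A_j\}=-2\pi ik_j\,\partial_{p_1}(h_j^2)$, we get
$$Q:=-\int_\Sigma[\alpha_1]=\partial_{p_1}(h_1^2-h_2^2)=\rho+p_1\partial_{p_1}\rho\ \ge\ \rho .$$

A compactly supported 2-form on $\operatorname{int}\Sigma$ with integral zero has a compactly supported primitive. Applying this to each term of $[\alpha_1]$, after subtracting a multiple of $d\beta_0$, and averaging over the group, we can write
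$$-[\alpha_1]=Q\,d\beta_0+d_\Sigma\nu .$$
Here we take $\beta_0=dt$ also on a collar of $\partial\Sigma$. The form $\nu$ is invariant, and is a finite sum of homogeneous functions times 1-forms supported in $\operatorname{int}\Sigma$.

**The Liouville form.** For $0\le\varepsilon\le1$ and $0<\delta\le1$, define the invariant forms
$$\alpha_\varepsilon'=\varepsilon\alpha_1-\varepsilon^2(\nu+Q\beta_0)+\delta Q\beta,\qquad \lambda_\varepsilon=p\,d\theta+\alpha'_\varepsilon .$$
We have $d_\Sigma\alpha'_\varepsilon=\varepsilon^2[\alpha_1]+\delta Q\,d\beta$ and $[Q\beta]=0$. Therefore, uniformly on $T^*K\times\Sigma$,
$$R(\alpha'_\varepsilon)=\bigl(\delta Q+O(\varepsilon^3+\varepsilon\delta)\,\rho\bigr)\,d\beta .$$
Fix a small $\varepsilon_0>0$ and put $\delta=\varepsilon_0^2/2$. Then $R(\alpha'_\varepsilon)>0$ for all $0\le\varepsilon\le\varepsilon_0$.

Over the end $s\ge1$ we have
$$\lambda_\varepsilon=p\,d\theta+q\,dt,\qquad q=(\delta s-\varepsilon^2)\,Q(p).\tag{1}$$
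Thus the end is a region of $T^*T$ with its canonical form, and the Liouville field is radial there.

Let $\widetilde X_\varepsilon$ be the compact region where $|p|\le2$ and, over the end, $q\le1$. For $|p|\ge1$, homogeneity shows that the Liouville field is $p\,\partial_p$ in the product coordinates. It therefore points outward along both faces, so $(\widetilde X_\varepsilon,\lambda_\varepsilon)$ is a family of Liouville domains.

The family ends at $\lambda_0=p\,d\theta+\delta Q\beta$. Continue it by replacing $Q$ with $Q_u=(1-u)Q+u$ for $0\le u\le1$, defining the domains in the same way. The curvature is $\delta Q_u\,d\beta>0$. The Liouville field is $p\,\partial_p$ plus a multiple of the Liouville field of $\beta$, and it is radial in $(p,q)$ over the end. So it still points outward. At $u=1$ we reach the product Weinstein domain $D^*K\times\Sigma$, up to scaling.

Put $\widetilde X=\widetilde X_{\varepsilon_0}$ and $X=\widetilde X/(\mathbb Z/10)$. The whole homotopy is equivariant, so both are Liouville homotopic to Weinstein domains.

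**The torus.** By (1), for $\varepsilon=\varepsilon_0$ the end is the region
$$\{q\ge-\delta Q(p)\}\subset T^*T .$$
It contains a neighbourhood of the zero section, which is the torus $\{p=0,\ s=2\}$. Since $Q\ge|p|$, every ray with $q\ge-\delta|p|$ stays in this region until it leaves $\widetilde X$. So the trapped set of a small disc bundle lies in the cone
$$\Gamma=\{q\le-\delta|p|\}.$$
The group acts on this torus freely by translations. Hence $X$ contains a disc cotangent bundle of the quotient torus $T'$, again with trapped set in $\Gamma$.

**Topology.** The manifold $X$ retracts onto $E\times T^{n-2}$, where $E=(S^1\times\Sigma)/(\mathbb Z/10)$ is the mapping torus of $g^{\pm1}$. The characteristic polynomial of $g$ on $H_1(\Sigma)$ is $z^4-z^3+z^2-z+1$, which equals $1$ at $z=1$. By the Wang sequence, $E\to S^1$ is a homology isomorphism. Hence so is
$$\pi=(10\theta_1,\theta_2,\dots,\theta_{n-1})\colon X\to T^{n-1}.$$
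On $T'$, the map $\pi$ is a circle bundle whose fibre is the $t$-circle $\gamma$. So any subtorus complementary to $\gamma$ maps to $X$ by a homology isomorphism.

The torus $\{p=0,\ s=2\}$ is Lagrangian throughout the homotopy to the product form. For the product form, $TX$ is the sum of the trivial bundle spanned by the $\partial_{\theta_j}$ and a line bundle pulled back from $E$. This line bundle is trivial because $H^2(E)=0$, and along $T'$ it is spanned by $\partial_t$. Thus $TX$ has a trivialization restricting to $\tau_{w'}$ for some $w'\in H^1(T')$. By twisting with a map $X\to U(1)$, we can prescribe $w'$ on a complement of $\gamma$.

**Narrowing the cone.** Choose a basis $e_1,\dots,e_{n-1},\gamma$ of $H_1(T')$, viewed as constant vector fields. Covectors $\xi\in\Gamma$ satisfy $\xi(\gamma)\le-c|\xi|$ for some $c>0$. After adding a large multiple of $\gamma$ to $e_1$, they also satisfy $\xi(e_1)\le-|\xi|$.

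If $n\ge3$, choose the trivialization so that $w'(e_2)=1$ and $w'(e_j)=0$ for $j\ne2$. Then choose an integer $b$ so that $w'(\gamma+be_2)$ equals the value of $w$ on the circle factor of $T$. If $n=2$, omit the term $be_2$.

Identify $T'$ with $K\times S^1$ using the basis
$$e_1,\ \dots,\ e_{n-1},\ \ \gamma+be_2+me_1 .$$
Properties 2 and 3 hold for every integer $m$. The new coordinates $p_j=\xi(e_j)$ do not depend on $m$, whereas on $\Gamma$ the new coordinate $q$ is at most $(\mathrm{const}-m)|\xi|$. So the directions in $\Gamma$ converge uniformly to $P$ as $m\to\infty$. This gives property 1. ∎

**Proof of Theorem A.** The Liouville form of $\widetilde X$ vanishes on the torus $\{p=0,\ s=2\}$. This torus bounds $K\times(\Sigma\cup\{1\le s\le2\})$. Since $\widetilde X$ is Liouville homotopic to $D^*K\times\Sigma$, the first claim follows from (F1).

For $n=2$, the domain $X$ is homotopy equivalent to $E$. Since $g$ is the Milnor monodromy of $y^2-x^5$, the manifold $E$ is the exterior of the $(2,5)$ torus knot. Make $X$ Weinstein and attach a Weinstein 2-handle along a Legendrian knot homotopic to the meridian. The result is simply connected and acyclic, and it contains the exact torus. ∎

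## 4. Proof of Theorem B

A *framing* of a symplectic $2n$-manifold $M$ will mean a homotopy class of fibrewise complex isomorphisms $TM\to TW$. We write $r\colon M\to W$ for the underlying map. A trivialization of $TM$ is a framing with $r$ constant. Framings that agree on the common subdomain glue over an amalgam.

### Step 1. Carrying the top homology of $V$ by tori

Let $m$ be the number of $n$-handles of $V$. Choose $m$ disjoint Darboux balls in $\widehat W\setminus W$, and a product Lagrangian torus $T_i$ in each. Along $T_i$, the standard trivialization of the ball is homotopic to $\tau_w$ for a primitive class $w$. Choose coordinates $T_i=K\times S^1$ in which $w=[d\theta_2]$. Set
$$U=W\sqcup D^*T_1\sqcup\dots\sqcup D^*T_m,$$
where each $D^*T_i$ has its *canonical* Liouville form. Let $P_i\subset\partial D^*T_i$ be the section $P$.

Inside the $i$-th ball, attach handles of indices $2,\dots,n-1$ to $D^*T_i$ to obtain an $(n-2)$-connected submanifold $N_i$. The handles embed by general position. We have $H_n(N_i)=\mathbb Z[T_i]$, and the Hurewicz map $\pi_n(N_i)\to H_n(N_i)$ is onto. By the Whitney trick, $[T_i]$ is represented by an embedded sphere $S_i\subset N_i$.

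Join these pieces by 1-handles to form
$$V''=W\natural N_1\natural\cdots\natural N_m\subset\widehat W .$$
By (F3), $V''$ is a Weinstein extension of $U$ with only subcritical handles. The inclusion into $\widehat W$ frames it. The attaching spheres have dimension at most $n-2$, so we may assume that they miss the $n$-manifolds $P_i$.

Now re-embed $V$ by replacing the core of its $i$-th $n$-handle with its connected sum with $S_i$, along disjoint arcs that otherwise avoid $f(V)$. An embedded $n$-sphere in $\mathbb R^{2n}$ is regularly homotopic to a round sphere [Sm]. So the new cores are regularly homotopic in $\widehat W$, rel boundary, to the old ones. Carry the normal framings along these homotopies. This gives an embedding $f'\colon V\to V''$ that is regularly homotopic to $f$ in $\widehat W$. In particular, $f'$ is almost symplectic and $rf'\simeq f$.

A class in $H^n(N_i)$ taking the value $1$ on $S_i$ pulls back under $f'$ to the cochain dual to the $i$-th $n$-handle. So $f'^*$ is onto in degree $n$, and $H^j(V'',f'(V))=0$ for all $j>n$.

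Let $\Omega=V''\setminus\operatorname{int}f'(V)$. By duality, $H_j(\Omega,\partial V'')=0$ for $j<n$. Both $\Omega$ and $\partial V''$ are simply connected, because the simply connected manifold $V''$ is built from either one by handles of index at least $n\ge3$. So $(\Omega,\partial V'')$ is $(n-1)$-connected. Since $n-1\le2n-4$, handle trading [Wa] shows that $\Omega$ is built from $\partial V$ by handles of index at most $n$.

By (F3), the manifold $V''$ has a second Weinstein structure $V'$, in the same almost complex class, which extends $V$. Lemma 2 now gives an exact embedding
$$V\longrightarrow Z=V''\cup H^{n-1}\cup H^n .$$
The framing extends over $Z$, the composite $V\to Z\to W$ is homotopic to $f$, and
$$H^n(Z,U)=H^n(V'',U)=0.\tag{2}$$

### Step 2. Positioning the last handle

Let $Z_0=V''\cup H^{n-1}$. Let $\Lambda_0\subset\partial V''$ and $\Lambda\subset\partial Z_0$ be the two attaching spheres. Generically $\Lambda_0$ misses each $P_i$, so we may regard $P_i$ as a submanifold of $\partial Z_0$.

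*We may assume that $\Lambda\cdot P_i=0$ for all $i$.* Indeed, reattach the cobordism along a contact isotopy of $\partial V''$ during which $\Lambda_0$ crosses $P_i$ algebraically $c_i$ times. This changes the class of $P_i$ in the complement of $\Lambda_0$ by $\pm c_i$ meridian spheres. In $\partial Z_0$ the meridian is isotopic to the belt sphere of $H^{n-1}$. The belt sphere has intersection number $\pm1$ with $\Lambda$, because $H_*(Z,V'')=0$. So $\Lambda\cdot P_i$ changes by $\pm c_i$. Any integers $c_i$ can be realized by smooth finger moves of $\Lambda_0$. Since $\Lambda_0$ is subcritical, these moves can be $C^0$-approximated by isotropic isotopies [CE, Chapter 7].

Make $\Lambda$ transverse to each $P_i$, with distinct $t$-coordinates at the intersection points.

*We may assume that each intersection point has $\theta=0$, and that near it $\Lambda$ coincides with a cosphere fibre.* Near $P_i$, use the coordinates $(\theta,y,t)$ with $y=p/|q|$. The contact form is $y\,d\theta-dt$, and $P_i=\{y=0\}$. By transversality, a sheet of $\Lambda$ through an intersection point has the form
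$$\theta=\theta_0+\nabla G(y),\qquad t=t_0+y\cdot\nabla G(y)-G(y),\qquad G(y)=O(|y|^2).$$
The contact flow generated by $\pm G(y)$ straightens this sheet to the fibre. Cut off the Hamiltonian near the intersection point. It still vanishes to second order along $P_i$, so its flow fixes $P_i$ pointwise and creates no intersections.

Next, for a smooth map $v\colon S^1\to\mathbb R^{n-1}$, the cotangent lift of the isotopy
$$(\theta,t)\mapsto(\theta+u\,v(t),\ t),\qquad 0\le u\le1,\tag{3}$$
preserves $P_i$. Cut off outside a neighbourhood of $P_i$, such an isotopy moves all the intersection points to $\theta=0$.

Finally, on each $t$-circle, match the intersection points in pairs $x_j^+,x_j^-$ of opposite signs so that no two pairs interlace. To do this, repeatedly remove two adjacent points of opposite signs. Let $t_j^\pm$ be the $t$-coordinate of $x_j^\pm$.

### Step 3. Removing the intersections

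For each $i$, attach Weinstein 1-handles to the side $q<0$ of the annulus $D^*S^1$, one at each pair $t_j^\pm$. The pairs do not interlace, so the resulting surface $\Pi_i$ is planar. Call its boundary circle $q>0$ *outer* and the other circles *inner*. Let $z_j$ be the saddle point of the $j$-th handle, and $a_j$ its stable arc.

Put
$$A=W\sqcup\bigsqcup_iD^*K\times\Pi_i\ \supset\ U .$$
Extend the framing over $A$ using the frame $\partial_\theta$, twisted by $e^{2\pi i\theta_2}$, and a trivialization of $T\Pi_i$ extending that of the annulus.

The set $\operatorname{Tr}(U,A)$ consists of the slices $\{t=t_j^\pm\}$ of the $P_i$. It misses $\operatorname{Tr}(U,Z_0)$. Let $M$ be the amalgam of $A$ and $Z_0$, enlarged by a collar. It is a framed Weinstein extension of $A$.

**Lemma 4.** *Let $\Delta\subset M$ be the closure of the union of the forward trajectories from $\Lambda$. Then $\Delta$ is an embedded Lagrangian cobordism, tangent to the Liouville field, from $\Lambda$ to a Legendrian $\Lambda'\subset\partial M$. It is orientable, and consists of a collar of $\Lambda$ with one 1-handle for each pair. The trajectories through*
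$$P'=\bigsqcup_i K\times(\text{inner boundary of }\Pi_i)\ \subset\ \partial A$$
*reach $\partial M$ and miss $\Delta$.*

*Proof.* Work in $\widehat M=\widehat A\cup\widehat Z_0$. The forward cone over $\Lambda$ is closed in $\widehat Z_0$. Any further limit point is a limit of points on trajectories whose starting points converge to $\Lambda\cap\operatorname{Tr}(Z_0,M)=\{x_j^\pm\}$.

Near $x_j^\pm$ the cone lies in the cotangent fibre of $T_i$ over $(0,t_j^\pm)$. The embedding $T^*T_i\to T^*K\times\widehat\Pi_i$ is the identity on the first factor. On the second factor it maps the two rays $\{t=t_j^\pm,\ q<0\}$ onto the two halves of $a_j\setminus\{z_j\}$. So the new limit points are exactly the sets $T_0^*K\times\{z_j\}$. Near them the closure coincides with the smooth Lagrangian $T_0^*K\times a_j$.

The Liouville field on $\Delta$ has one zero of index one for each pair, and no trajectories between zeros. Every nonconstant trajectory runs from $\Lambda$ or a zero to $\Lambda'$ or a zero. This gives the handle decomposition.

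Orient the cone using an orientation of $\Lambda$. The sign of an intersection point records whether this agrees with the standard orientation of the cotangent fibre. The arc $a_j$ leaves through $x_j^+$ with $q$ decreasing and returns through $x_j^-$ with $q$ increasing. So an orientation of $T_0^*K\times a_j$ agrees with the fibre orientation at exactly one end. The two signs are opposite, so the orientation of the cone extends over each 1-handle.

A trajectory through $P'$ either lies outside $\widehat U$, or comes from a point of some $P_i$ with $t\ne t_j^\pm$. In both cases it avoids $\operatorname{Tr}(A,M)=\operatorname{Tr}(U,Z_0)$ and the cone over $\Lambda$. It also avoids the sets $T_0^*K\times\{z_j\}$. ∎

By Lemma 4, the parametrization $\Lambda\cong\partial D^n$ extends to an embedding $\Delta\subset D^n$. Its image is a collar of $\partial D^n$ together with neighbourhoods of disjoint arcs. Let $\Delta'$ be the closure of $D^n\setminus\Delta$, so that $\partial\Delta'=\Lambda'$. By (F5), form
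$$Z^+=M\cup_{\Lambda'}T^*\Delta' .$$
This is a Weinstein extension of $A$ whose trapped set misses $P'$.

The union $\Delta\cup\Delta'$ is a Lagrangian disc, tangent to the Liouville field and attached to $Z_0$ along $\Lambda$. The Lagrangian neighbourhood theorem identifies a neighbourhood of $Z_0\cup\Delta\cup\Delta'$ with $Z_0$ plus a thin handle along $\Lambda$. So $Z$ embeds in $Z^+$, and the embedding is exact because $H^1(Z,Z_0)=0$.

Up to homotopy, $Z^+$ is obtained from the abstract union $M\cup_\Lambda D^n$ by adding one 2-cell for each 1-handle of $\Delta$. By excision, $H^*(M\cup_\Lambda D^n,A)=H^*(Z,U)$. Since $n\ge3$, equation (2) gives
$$H^n(Z^+,A)=0.\tag{4}$$

**Extending the framing.** Let $\mathrm{Fr}$ be the complex frame bundle of $W$. A real frame of a Lagrangian is a complex frame of the ambient manifold. So the standard frame of $D^n$ gives two maps:

- $\Phi_0\colon D^n\to\mathrm{Fr}$, from the core of $H^n$ and the framing of $Z$;
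- $\Phi\colon\Delta\to\mathrm{Fr}$, from the framing of $M$.

They agree on $\Lambda$. The obstruction to a homotopy $\Phi\simeq\Phi_0|_\Delta$ rel $\Lambda$ consists of one element $d_j\in\pi_1(\mathrm{Fr})$ for each 1-handle. This group is a quotient of $\pi_1U(n)=\mathbb Z$, since $W$ is simply connected.

Before forming $\Delta$, we may apply the isotopy (3) with $v$ supported near $t_j^+$ and equal, on a smaller neighbourhood, to $k$ times the second basis vector. For an integer $k$, the germs of $\Lambda$ at all intersection points return to themselves. So $\Phi$ is unchanged along the cores of the 1-handles.

Meanwhile the frame at $x_j^+$ is translated $k$ times around the $\theta_2$-circle. Since $w=[d\theta_2]$, it traces $\pm k$ times the generator of $\pi_1U(n)$. Carrying $\Phi_0$ along the isotopy therefore changes $d_j$ by $\pm k$, and leaves the other obstructions unchanged.

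We may thus assume that all $d_j$ vanish. Then $\Phi$ extends over $D^n$ to a map homotopic to $\Phi_0$ rel $\Lambda$. This frames $Z^+$ compatibly with the embedding $Z\to Z^+$.

### Step 4. Killing the tori

The planar surface $\Pi_i$ has a second Weinstein structure. Start with one annulus $D^*\gamma$ for each inner circle $\gamma$, and join these annuli in a tree by 1-handles on their sides $q>0$. After scaling and adding collars, we may take the two Liouville forms to agree near $\partial\Pi_i$. On a surface, linear interpolation between them is a Liouville homotopy.

Taking products with $D^*K$ gives a Liouville homotopy of $A$ that is constant on $W$ and near $P'$. By (F2), it deforms $Z^+$ to a Weinstein extension $Z^{++}$ of
$$U'=W\sqcup\bigsqcup_\gamma D^*(K\times\gamma).$$
For each torus $K\times\gamma$, the section $P$ flows into $P'$. So it has a neighbourhood $O_\gamma$ disjoint from the compact set $\operatorname{Tr}(U',Z^{++})$. The framing along $K\times\gamma$ is $\tau_{w_\gamma}$ for a class with $w_\gamma|_K=[d\theta_2]$.

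Apply Proposition 3 to $(O_\gamma,w_\gamma)$ to obtain $X_\gamma\supset D^*(K\times\gamma)$. By Lemma 1 we can form the amalgam $Y$ of $Z^{++}$ and $W\sqcup\bigsqcup X_\gamma$ over $U'$. It is framed, and it is a Weinstein extension of $W\sqcup\bigsqcup X_\gamma$.

Each $X_\gamma$ is Liouville homotopic to a Weinstein domain. So by (F2), after a Liouville homotopy, *$Y$ is a Weinstein extension of $W$*. By (F1) we have exact embeddings
$$V\to Z\to Z^+\to Y .$$
The map $r\colon Y\to W$ is homotopic to the identity on $W$ and to $f$ on $V$.

We claim that
$$H^n(Y,W)=0.\tag{5}$$
Let $A^+$ be the union of $A$ and the $X_\gamma$. By excision and (4), $H^n(Y,A^+)=0$. The surface $\Pi_i$ retracts to a wedge of the circles $\gamma$. So each component of $A^+$ other than $W$ is homotopy equivalent to several $X_\gamma$ glued along one copy of $K$. By property 2 of Proposition 3, it has the homology of the $(n-1)$-torus $K$. Thus $H^n(A^+,W)=0$, and (5) follows from the exact sequence of the triple $(Y,A^+,W)$.

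### Step 5. Restoring the topology of $W$

For $2\le k\le n$, any element in the kernel of $r_*\colon\pi_{k-1}Y\to\pi_{k-1}W$ can be killed by a Weinstein $k$-handle over which the framing extends. To see this, represent the element in $\partial Y$, using that $(Y,\partial Y)$ is $(n-1)$-connected. A null-homotopy in $W$ trivializes $TY=\xi\oplus\mathbb C$ along the sphere, where $\xi$ is the contact structure. Since $U(n)/U(n-1)=S^{2n-1}$, this trivialization destabilizes to an isomorphism
$$(TS^{k-1}\otimes\mathbb C)\oplus\mathbb C^{n-k}\cong\xi .$$
The h-principle for isotropic immersions [CE, Chapter 7] realizes it by an isotropic sphere with trivialized symplectic normal bundle. Generically the sphere is embedded, and we attach the handle along it.

Using handles of indices $2,\dots,n-1$, make $Y$ simply connected and $(Y,W)$ $(n-2)$-connected. Equation (5) persists. The pair $(Y,W)$ has cells of dimension at most $n$, so (5) and the universal coefficient theorem show that $H_n(Y,W)=0$ and that $H_{n-1}(Y,W)$ is free. Since $r$ is a homotopy retraction, the Hurewicz theorem gives
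$$H_{n-1}(Y,W)\cong\ker\bigl(r_*\colon\pi_{n-1}Y\to\pi_{n-1}W\bigr).$$
Attach Weinstein $n$-handles along a basis of this group.

The result is a Weinstein extension $W\cup C$ with $H_*(C,\partial W)=0$. Since $n\ge3$, the cobordism $C$ and both its boundary components are simply connected. By the h-cobordism theorem, $C$ is smoothly trivial. The map $r$ is now a homotopy inverse of the inclusion of $W$, so the exact embedding $V\to W\cup C$ is homotopic to $f$. ∎

## 5. Proofs of the corollaries

Every Weinstein domain is Weinstein homotopic to a Stein domain [CE, Chapter 13], so it suffices to construct Weinstein structures.

**Proof of Corollary C.** A totally real embedding $L\to\mathbb C^n$ extends to an almost symplectic embedding of $D^*L$ into a ball. Apply Theorem B and take the completion.

Conversely, up to a reflection, every almost complex structure on $\mathbb R^{2n}$ is homotopic to the standard one. So a Lagrangian embedding for any symplectic form is formally totally real in $\mathbb C^n$. Gromov's h-principle for totally real embeddings [G2] gives a totally real embedding.

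Product tori are totally real, and every closed orientable 3-manifold has a totally real embedding in $\mathbb C^3$ [F]. ∎

**Proof of Corollary D.** By the Hurewicz theorem and the Whitney trick, every class in $H_3(W)$ is represented by an embedded sphere. Its normal bundle is trivial because $\pi_2SO(3)=0$. Moreover,
$$\pi_3(SO(6)/U(3))=\pi_3(\mathbb{CP}^3)=0 .$$
So any orientation-preserving identification of a tubular neighbourhood with $D^*S^3$ is almost symplectic, and Theorem B applies. For the last statement, take $W=B^6$ and let $V$ be a disjoint union of $k$ copies of $D^*S^3$. ∎

## References

[BRW] J. Breen, A. Roy, L. Wang, *Nearly Lefschetz fibrations, Stein structures, and regular Lagrangians*, arXiv:2610.08440.

[CE] K. Cieliebak, Y. Eliashberg, *From Stein to Weinstein and Back*, AMS, 2012.

[CLMM] K. Cieliebak, O. Lazarev, T. Massoni, A. Moreno, *Floer theory of Anosov flows in dimension three*, arXiv:2211.07453.

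[DG] G. Dimitroglou Rizell, R. Golovko, *Instability of Legendrian knottedness, and non-regular Lagrangian concordances of knots*, arXiv:2409.00290; *Non-regular Lagrangian concordances between Lagrangian fillable Legendrian knots*, arXiv:2509.13594.

[E] Y. Eliashberg, *Weinstein manifolds revisited*, arXiv:1707.03442.

[EGL] Y. Eliashberg, S. Ganatra, O. Lazarev, *Flexible Lagrangians*, arXiv:1510.01287.

[EM] Y. Eliashberg, E. Murphy, *Lagrangian caps*, Geom. Funct. Anal. 23 (2013).

[F] F. Forstnerič, *On totally real embeddings into $\mathbb C^n$*, Exposition. Math. 4 (1986).

[G1] M. Gromov, *Pseudo holomorphic curves in symplectic manifolds*, Invent. Math. 82 (1985).

[G2] M. Gromov, *Partial Differential Relations*, Springer, 1986.

[K] T. Kragh, *Parametrized ring-spectra and the nearby Lagrangian conjecture*, with an appendix by M. Abouzaid, Geom. Topol. 17 (2013).

[L1] O. Lazarev, *H-principles for regular Lagrangians*, arXiv:1808.05993.

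[L2] O. Lazarev, *Simplifying Weinstein Morse functions*, arXiv:1808.03676.

[L3] O. Lazarev, *Maximal contact and symplectic structures*, arXiv:1810.11728.

[Ml] M.-P. Muller, *Une structure symplectique sur $\mathbb R^6$ avec une sphère lagrangienne plongée et un champ de Liouville complet*, Comment. Math. Helv. 65 (1990).

[Mu] E. Murphy, *Closed exact Lagrangians in the symplectization of contact manifolds*, arXiv:1304.6620.

[Se] P. Seidel, *Disjoinable Lagrangian spheres and dilations*, arXiv:1307.4819.

[SS] P. Seidel, I. Smith, *The symplectic topology of Ramanujam's surface*, Comment. Math. Helv. 80 (2005).

[Sm] S. Smale, *The classification of immersions of spheres in Euclidean spaces*, Ann. of Math. 69 (1959).

[Wa] C. T. C. Wall, *Geometrical connectivity I*, J. London Math. Soc. (2) 3 (1971).

[We] A. Weinstein, *Fat bundles and symplectic manifolds*, Adv. Math. 37 (1980).
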